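\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=25cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{ques}[equation]{Question}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\Si{\Sigma}
\def\eps{\varepsilon}
\def\pihalf{\frac{\pi}{2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Centers and circumradii of convex subsets\\ of spherical buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Tits' Center Conjecture for all spherical buildings by settling the remaining type $H_4$. This follows from results on the strong form of the conjecture, where the convex set need not be a subcomplex. We prove the strong form for closed convex sets containing a chamber, in every type and dimension; for all closed convex subsets of buildings of dimension at most three; and for top-dimensional ones in dimension four. We also construct a convex subset which is not a subbuilding and lies in no ball of radius $\pihalf$. This gives a negative answer to a question of Kleiner and Leeb.
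\end{abstract}

\section{Introduction}

The following conjecture goes back to work of J.\ Tits in the 1950s. We state it in the generality of \cite{Ramos}, where buildings are not required to be thick.

\begin{conj}[Center Conjecture]\label{cc}
If a convex subcomplex $K$ of a spherical building $B$ is not a subbuilding, then $Stab_{Aut(B)}(K)$ fixes a point of $K$.
\end{conj}

The classical types were settled by M\"uhlherr and Tits \cite{MT}, the types $F_4$ and $E_6$ by Leeb and Ramos-Cuevas \cite{LR}, and the types $E_7$ and $E_8$ by Ramos-Cuevas \cite{Ramos}. The outcome is that Conjecture~\ref{cc} holds whenever $B$ has no factor of type $H_4$ \cite[Cor.\ 1.3]{Ramos}. M\"uhlherr and Weiss \cite{MW} found another proof for top-dimensional subcomplexes of thick buildings. The type $H_4$ remained open, cf.\ \cite[Sec.\ 2.3]{Struyve}.

The convex sets that arise in invariant theory and at infinity of symmetric spaces are usually not subcomplexes. We call a convex subset $C$ a {\em subbuilding} if each of its points has an antipode in $C$. For subcomplexes this agrees with the usual notion \cite[Prop.\ 4.5]{Ramos}. The following stronger conjecture is studied in \cite{BMR,BMR2}.

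\begin{conj}[Strong Center Conjecture]\label{scc}
If a closed convex subset $C$ of a spherical building $B$ is not a subbuilding, then $Stab_{Aut(B)}(C)$ fixes a point of $C$.
\end{conj}

Balser and Lytchak \cite{BL} proved this for $\dim C\leq2$. In higher dimensions it is known for subcomplexes as above and for certain special sets, such as those coming from invariant theory \cite{BMR}. It would follow from a positive answer to a question of Kleiner and Leeb \cite[Question 1.5]{KL2}, which we quote in the version of \cite[Question 1.1]{LR}.

\begin{ques}\label{gap}
Is a convex subset $C$ of a spherical building always a subbuilding or contained in a closed ball of radius $\pihalf$ centered in $C$?
\end{ques}

The answer is yes if $\dim C\leq1$, and also for several classes of subcomplexes \cite{Ramos2}.

Our main result is the following.

\begin{thm}\label{main}
Conjecture~\ref{scc} holds in each of these cases:
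\begin{enumerate}
\item[(a)] $C$ contains a chamber of $B$;
\item[(b)] $\dim B\leq3$;
\item[(c)] $\dim C=\dim B=4$;
\item[(d)] $\dim C=\dim B$ and all irreducible factors of $B$ have dimension $\leq3$.
\end{enumerate}
\end{thm}

Buildings of type $H_4$ have dimension three, so the last restriction in the main theorem of \cite{Ramos} and its corollaries on Conjecture~\ref{cc} disappears.

\begin{cor}\label{allcc}
The Center Conjecture~\ref{cc} holds for all spherical buildings.
\end{cor}

We do not prove Conjecture~\ref{scc} in full. Our second theorem shows that it cannot be proved by way of Question~\ref{gap}.

\begin{thm}\label{example}
There is a finite thick spherical building $B$ of dimension three and a closed convex subset $C\subset B$ which is not a subbuilding and is not contained in any closed ball of radius $\pihalf$ in $B$. Thus the answer to Question~\ref{gap} is no.
\end{thm}

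The proof of Theorem~\ref{main} has two ingredients. The first, Proposition~\ref{roots}, says that if there is no fixed point, then all points of root type in $C$ have antipodes in $C$. The idea of treating these points first is taken from \cite{Ramos}, where the corresponding statement for subcomplexes takes up most of the $E_8$-case. Points of root type are also central to \cite{MW}, where root groups and results of Timmesfeld are used. Our argument is a short metric version of the classical proof of Engel's theorem, in the form given by Jacobson \cite[Ch.\ II]{Jacobson}. It needs neither thickness nor a subcomplex.

The second ingredient, Proposition~\ref{faces}, shows that a top-dimensional convex set of circumradius $>\pihalf$ must contain whole faces of the building. Here we use weighted configurations which are semistable in the sense of Kapovich, Leeb and Millson \cite{KLM}.

\section{Preliminaries}

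\subsection{Spherical buildings}\label{sec:buildings}

We regard spherical buildings as CAT(1) spaces modelled on a Coxeter complex $(S,W)$, as in \cite[Sec.\ 3]{KL}. The following facts can be found there.

A building splits as a spherical join
\begin{equation}\label{derham}
B=B_0\circ B_1\circ\dots\circ B_m ,
\end{equation}
where $B_0$ is a possibly empty sphere with trivial Weyl group and $B_1,\dots,B_m$ are the irreducible factors. Automorphisms preserve $B_0$ and permute the other factors. If $B_0$ is empty, the chambers are simplices.

The Weyl group can be replaced by any larger finite reflection group; this subdivides the chambers. Conversely, discarding the walls along which $B$ does not branch gives the {\em thick structure} of $B$, which is preserved by all isometries \cite[Sec.\ 3.7]{KL}. A thick irreducible building of dimension $\geq2$ has type $A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$ or $F_4$ \cite{Tits}.

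A {\em root point} is the center of a hemisphere bounded by a wall. Automorphisms preserve the set of root points. If $W$ is nontrivial, every chamber contains a root point.

A subset is {\em convex} if it contains the segment $xy$ between any two of its points at distance $<\pi$. Points at distance $\pi$ are {\em antipodal}. We write $\Si_xC$ for the link of a closed convex set $C$ at $x$. Dimension means geometric dimension, defined inductively by means of links. By induction, $\dim C=\dim B$ if and only if $C$ contains a nonempty open subset of a chamber.

If $x,\hat x\in B$ are antipodal, the geodesics of length $\pi$ between them fill out a copy of the suspension of $\Si_xB$ \cite[Lemma 3.6.1]{KL}. This copy contains every chamber through $x$, because such a chamber lies in an apartment with $\hat x$. Consequently, if $x,\hat x\in C$, then $C$ contains the suspension of $\Si_xC$.

\begin{thm}[{\cite[Thm.\ 1.1, Prop.\ 1.4, Lemma 3.1]{BL}}]\label{BLthm}
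Let $C\subseteq B$ be nonempty, closed and convex.
\begin{enumerate}
\item[(i)] If $\dim C\leq2$, then $C$ is a subbuilding or $Isom(C)$ has a fixed point.
\item[(ii)] If $C$ lies in a closed ball of radius $\pihalf$ centered in $C$, then $Isom(C)$ has a fixed point.
\item[(iii)] If $C$ contains a unit sphere of dimension $\dim B$, then $C$ is a subbuilding.
\end{enumerate}
\end{thm}

\subsection{The Euclidean cone}

Let $E$ be the Euclidean cone over $B$. It is a complete CAT(0) space, and we identify $B$ with its unit sphere. The cones over apartments are called {\em flats}. We use the same names for chambers and faces as for the cones over them.

Any two points $x,y\in E$ lie in a flat. The norm $|x|$, the sum $x+y$ and the inner product $\ip xy$ computed there do not depend on the flat. (Addition is not associative.) The function $\ip{\cdot}{y}$ is linear on each chamber. If the types and norms of $x$ and $y$ are prescribed, then $\ip xy$ takes at most $|W|$ values.

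For a chamber $c$ in a flat $F$, let $\rho=\rho_{F,c}:E\to F$ be the retraction centered at $c$. It is $1$-Lipschitz and preserves types and norms. Hence
\[
\ip{\rho x}{\rho y}\geq\ip xy,\qquad\text{with equality if }x\in c.
\]
Taking $x,y\in F$ and $x+y\in c$, we obtain
\begin{equation}\label{concave}
\ip{x+y}{z}=\ip{x}{\rho z}+\ip{y}{\rho z}\geq\ip xz+\ip yz .
\end{equation}
Thus $\ip{\cdot}{z}$ is concave.

The cone $X$ over a closed convex set $C\subseteq B$ is closed and convex in $E$. The nearest point projection $P:E\to X$ satisfies $d(x,y)^2\geq d(x,Px)^2+d(Px,y)^2$ for $y\in X$. Putting $y=0$, or letting $y$ tend to infinity along a ray, gives
\begin{equation}\label{proj}
|x|^2\geq|Px|^2+d(x,Px)^2,\qquad \ip{Px}{y}\geq\ip xy\quad\text{for }y\in X.
\end{equation}

Finally, a downward directed family of nonempty bounded closed convex subsets of $E$ has a common point, since their points nearest to the origin form a Cauchy net. We call this the {\em intersection property}.

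\section{Convex subsets}

In this section and the next, $C\subseteq B$ is a nonempty closed convex subset, $X\subseteq E$ is the cone over it, and $G$ is a group of automorphisms of $B$ preserving $C$. Let $\A$ be the $G$-invariant set of points of $C$ which have no antipode in $C$.

\begin{lem}\label{fix}
If a $G$-invariant set $Y\subseteq C$ lies in a closed ball of radius $\pihalf$ centered at a point of $Y$, then $G$ fixes a point of $C$.
\end{lem}
\begin{proof}
The ball is convex, so Theorem~\ref{BLthm}(ii) applies to the closed convex hull of $Y$.
\end{proof}

The next lemma is a variant of \cite[Lemma 4.4]{Ramos}.

\begin{lem}\label{propagate}
If an interior point $m$ of a segment $xy\subseteq C$ has an antipode in $C$, then so does $x$. In particular, $\A$ is convex.
\end{lem}
\begin{proof}
There is a geodesic in $C$ from $m$ to its antipode which starts in the direction of $y$. Together with $xm$ it forms a local geodesic of length $>\pi$. The initial piece of length $\pi$ is a geodesic and ends at an antipode of $x$.
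\end{proof}

\subsection{Root points}

\begin{prop}\label{roots}
Let $B$ be of type $A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$ or $F_4$, not necessarily thick. If $G$ has no fixed point in $C$, then $\A$ contains no root point.
\end{prop}
\begin{proof}
Fix a reduced crystallographic root system with Weyl group $W$. It determines a copy of itself in each flat, and we call the elements of these copies {\em root vectors}. If $r,s$ are root vectors which are not antipodal and $\ip rs<0$, then $r+s$ is a root vector and
\begin{equation}\label{obtuse}
\ip rs=-\tfrac12\max(|r|^2,|s|^2),\qquad\ip{r}{r+s}\geq0 .
\end{equation}
The inequality holds because the ratio of squared root lengths is at most $2$.

Let $R$ be the set of root vectors whose directions lie in $\A$, and suppose that $R\neq\emptyset$. No two elements of $R$ are antipodal. By Lemma~\ref{propagate}, $r+s\in R$ whenever $r,s\in R$ and $\ip rs<0$.

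Call $R'\subseteq R$ {\em positive} if there is $z\in E$ with $\ip zs>0$ for all $s\in R'$. It suffices to show that $R$ is positive. Indeed, choose $r\in R$ with $\ip zr$ maximal. If $s\in R$ and $\ip rs<0$, then $\ip{z}{r+s}>\ip zr$ by \eqref{concave}, which is impossible. So $\ip rs\geq0$ for all $s\in R$, and Lemma~\ref{fix} yields a fixed point.

There is a constant $M$ such that each chamber $c$ contains a point $z_c$ with $|z_c|\leq M$ and $|\ip{z_c}{s}|\geq1$ for all root vectors $s$. Since $\ip{\cdot}{s}$ does not change sign on a chamber, $R'$ is positive if and only if the closed convex set
\[
\{z\in E:\ |z|\leq M,\ \ip zs\geq1\text{ for all }s\in R'\}
\]
is nonempty. By the intersection property and Zorn's lemma there is a maximal positive subset $R'$. Fix $z$ with $\ip zs\geq1$ for all $s\in R'$.

Suppose that $R'\neq R$, and choose $r\in R\setminus R'$ with $\ip zr$ maximal. Then $\ip zr\leq0$, by maximality of $R'$. By \eqref{concave} and the choice of $r$,
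\begin{equation}\label{normalize}
s\in R',\quad\ip rs<0\quad\Longrightarrow\quad r+s\in R'.
\end{equation}
Let $F$ be a flat containing $z$ and $r$. Put $z_t=z+tr$, and define $t_0\geq0$ by $\ip{z_{t_0}}{r}=0$. We claim that $\ip{z_t}{s}\geq1$ for all $s\in R'$ and $0\leq t\leq t_0$.

Divide $[0,t_0]$ into finitely many intervals, on each of which $z_t$ stays in one chamber $c\subset F$. Consider one of them and let $\rho=\rho_{F,c}$. On this interval $\ip{z_t}{s}=\ip{z_t}{\rho s}$ has slope $\ip{r}{\rho s}$. Suppose that the slope is negative. Then $\ip rs\leq\ip{r}{\rho s}<0$, so $\rho s$ is not antipodal to $r$, and \eqref{obtuse} forces $\ip rs=\ip{r}{\rho s}$. The $1$-Lipschitz map $\rho$ therefore preserves the distance between $r$ and $s$, and sends their midpoint to the midpoint of $r$ and $\rho s$. That is, $\rho(r+s)=r+\rho s$. Throughout the interval we get
\[
\ip{z_t}{s}=\ip{z_t}{r+s}-\ip{z_t}{r}\geq\ip{z_t}{r+s}\geq\ip{z}{r+s}+t\ip{r}{r+s}\geq1,
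\]
using \eqref{concave}, \eqref{obtuse} and \eqref{normalize}. So on each interval $\ip{z_t}{s}$ is nondecreasing or at least $1$. This proves the claim.

The functions $t\mapsto\ip{z_t}{s}$ are uniformly Lipschitz. For $t$ slightly larger than $t_0$, the point $z_t$ thus shows that $R'\cup\{r\}$ is positive, a contradiction.
\end{proof}

\begin{prop}\label{chamber}
Let $B$ be any spherical building. If $C$ contains a chamber and $\A$ contains no root point, then $C$ contains a unit sphere of dimension $\dim B$ and is a subbuilding.
\end{prop}
\begin{proof}
We use induction on $\dim B$. If $W$ is trivial, the chamber is the whole sphere. Otherwise it contains a root point $r$, which has an antipode $\hat r\in C$. This settles the case $\dim B=0$. In general $C$ contains the suspension of $\Si_rC$, and $\Si_rC$ contains a chamber of $\Si_rB$. So it suffices to show that each root point $\xi$ of $\Si_rB$ lying in $\Si_rC$ has an antipode in $\Si_rC$.

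The geodesic from $r$ to $\hat r$ with initial direction $\xi$ lies in $C$ and in an apartment. The walls of the link of $r$ in this apartment come from the walls through $r$. Hence the midpoint $m$ of the geodesic is a root point of $B$, and it has an antipode in $C$. Take $u\neq r$ on $rm$ so close to $r$ that both lie in one chamber. By Lemma~\ref{propagate}, $u$ has an antipode $\hat u\in C$. Now $r$ lies on a geodesic from $u$ to $\hat u$, so the direction of $r\hat u$ at $r$ is an antipode of $\xi$ in $\Si_rC$.
\end{proof}

\subsection{Faces contained in a convex subset}

In this subsection we make the following assumptions.
\begin{quote}
$(\ast)$ The chambers of $B$ are simplices, $\dim C=\dim B$, and $C$ lies in no closed ball of radius $\pihalf$ centered in $C$.
\end{quote}
Put $N=\dim B+1$. A function
\[
f=\ip{y_1}{\cdot}+\dots+\ip{y_k}{\cdot},\qquad y_i\in X,
\]
is {\em admissible} if $f\leq0$ on $E$ and if $N$ of the $y_i$ are linearly independent vectors in a single chamber. The condition $f\leq0$ is semistability in the sense of \cite{KLM}.

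\begin{lem}\label{admissible}
Admissible functions exist, and their zeros lie in $X$.
\end{lem}
\begin{proof}
Choose linearly independent $y_1,\dots,y_N\in X$ in one chamber, and let $z$ be their sum. Retracting from this chamber, we find a constant $M$ such that $|x|\leq M\ip xz$ whenever $\ip{x}{y_i}\geq0$ for $i=1,\dots,N$. For finite sets $Y$ with $\{y_1,\dots,y_N\}\subseteq Y\subset X$ consider the closed convex sets
\[
\{x\in X:\ |x|\leq M,\ \ip xz\geq1,\ \ip xy\geq0\text{ for all }y\in Y\}.
\]
By $(\ast)$ they have no common point, so one of them is empty. For the corresponding set $Y=\{y_1,\dots,y_k\}$, no nonzero $x\in X$ satisfies $\ip{x}{y_i}\geq0$ for all $i$.

As $v$ runs through the vertices of $B$, the vector $a(v)=(\ip{v}{y_i})_i\in\R^k$ takes finitely many values. These generate a closed convex cone $\Lambda$. Suppose that a combination $\sum c_ja(v_j)$ with $c_j\geq0$ is nonzero and has nonnegative entries. Add the vectors $c_jv_j$ one at a time to get a point $x\in E$. By \eqref{concave} and \eqref{proj}, the numbers $\ip{Px}{y_i}$ are nonnegative and not all zero. This contradicts the choice of $Y$. So $\Lambda$ can be strictly separated from the standard simplex: there are $m_1,\dots,m_k>0$ such that $f=\sum\ip{m_iy_i}{\cdot}$ is nonpositive at all vertices. Being linear on chambers, $f$ is admissible.

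Now let $f=\sum\ip{y_i}{\cdot}$ be any admissible function and let $f(x)=0$. As $f(Px)\leq0$, \eqref{proj} gives $\ip{Px}{y_i}=\ip{x}{y_i}$ for all $i$. Retracting from a chamber which contains $N$ independent vectors $y_i$, we see that $x$ and $Px$ have the same image. Hence $|Px|=|x|$, and $x=Px$ by \eqref{proj}.
\end{proof}

\begin{prop}\label{faces}
Under the assumptions $(\ast)$, $C$ contains a chamber, or a face with at least three vertices in $\A$.
\end{prop}
\begin{proof}
Let $\tau$ be a maximal face on which some admissible function $f=\sum\ip{y_i}{\cdot}$ vanishes. We allow the empty face, whose cone is the origin. By Lemma~\ref{admissible}, $\tau$ exists and lies in $C$. Let $v_1,\dots,v_d$ be its vertices. We assume that $\tau$ is not a chamber and that each $v_j$ with $j\geq3$ has an antipode $\hat v_j\in C$, and derive a contradiction.

For $y\in E$ put $p(y)=(\ip{y}{v_j})_j\in\R^d$. Let $n(y)$ be the distance from $y$ to the linear span of $\tau$ in a flat containing both. It is determined by $|y|$ and $p(y)$. The vectors $p(v_j)$ form a basis of $\R^d$, and
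\[
p(\hat v_j)=-p(v_j),\qquad n(v_j)=n(\hat v_j)=0.
\]
Let $\Omega\subseteq\R^d$ be the open set of all $\sum a_jp(v_j)$ with $a_j>0$ for $j\leq2$.

The vectors $p(y_i)$ span $\R^d$, because $f$ is admissible, and their sum is zero, because $f$ vanishes on $\tau$. So they generate $\R^d$ as a convex cone. The quotient of $\R^d$ by the span of the $p(v_j)$, $j\geq3$, has dimension $\leq2$. Carath\'eodory's theorem for cones, applied in this quotient, gives $y,y'\in X$ with
\begin{equation}\label{omega}
-p(y)-p(y')\in\Omega .
\end{equation}
This is an open condition. The points of $X$ lying in interiors of chambers are dense in $X$: add to a given point the small multiples of the points in an open subset of a chamber contained in $X$. Since $\tau$ is not a chamber, $n>0$ at such points. After perturbing and rescaling $y$ slightly, and exchanging $y$ and $y'$ if necessary, we may therefore assume that $n(y)>n(y')$.

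By \eqref{omega} we can complete $y,y'$ by nonnegative multiples of the $v_j$ and $\hat v_j$ to a family $w_1,\dots,w_l\in X$ with $\sum p(w_i)=0$. The function $g=\sum\ip{w_i}{\cdot}$ vanishes on $\tau$. Take a flat $F$ containing $\tau$ and $y$. For $w\in F$ let $w^\perp$ denote the component orthogonal to $\tau$, and put $q=v_1+\dots+v_d$. For small $\eps>0$, the point $x=q+\eps y^\perp$ lies in a chamber $c\subset F$ containing $\tau$. The retraction $\rho=\rho_{F,c}$ preserves $p$ and $n$, so $\sum\rho w_i=y^\perp+(\rho y')^\perp$. Hence
\[
g(x)=\eps\,\ip{y^\perp+(\rho y')^\perp}{y^\perp}\geq\eps\, n(y)\bigl(n(y)-n(y')\bigr)>0 .
\]

Let $V$ be the set of vertices outside $\tau$ which span a face together with $\tau$. We have just seen that $g$ is positive at some element of $V$. By maximality of $\tau$, $f$ is negative on $V$. The pair $(f,g)$ takes finitely many values on $V$. So there is $t>0$ such that $f+tg\leq0$ on $V$, with equality at some $v\in V$. Then $f+tg\leq0$ on all chambers containing $\tau$. These form a neighborhood of $q$, where the function vanishes. By concavity $f+tg\leq0$ on all of $E$. Thus $f+tg$ is admissible and vanishes on the face spanned by $\tau$ and $v$, contrary to the choice of $\tau$.
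\end{proof}

\section{The Center Conjecture}

Throughout this section we assume that $G$ has no fixed point in $C$, and we have to show that $C$ is a subbuilding. By Lemma~\ref{fix}, $C$ lies in no closed ball of radius $\pihalf$ centered in $C$.

\subsection{The reducible case}

\begin{lem}\label{join}
Decompose $B$ as in \eqref{derham}, and suppose that Conjecture~\ref{scc} holds for $C_i=C\cap B_i\subseteq B_i$ for all $i\geq1$. Then each $C_i$, $i\geq0$, is empty or a subbuilding. If moreover $\dim C=\dim B$, then $C$ is a subbuilding.
\end{lem}
\begin{proof}
Conjecture~\ref{scc} also holds for $C_0$, since a closed convex subset of a sphere is a subsphere or has intrinsic circumradius $\leq\pihalf$. If the stabilizer of $B_i$ in $G$ fixed a point of $C_i$, the $G$-orbit of this point would meet each factor at most once. It would have diameter $\leq\pihalf$, contrary to Lemma~\ref{fix}. This proves the first assertion.

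Now let $\dim C=\dim B$. Subdivide $B_0$ by coordinate hyperplanes, so that $(\ast)$ holds. (The subdivision need not be $G$-invariant.) Each vertex lies in a factor, so no vertex belongs to $\A$. By Proposition~\ref{faces}, $C$ contains a chamber. The components of an interior point $x$ of this chamber lie in the sets $C_i$ and have antipodes there. These combine to an antipode of $x$ in $C$. Hence $C$ contains the suspension of the sphere $\Si_xC=\Si_xB$, and Theorem~\ref{BLthm}(iii) applies.
\end{proof}

\subsection{Buildings of dimension three and four}

\begin{prop}\label{lowrank}
If $B$ is thick and irreducible and $\dim C=\dim B\in\{3,4\}$, then $C$ is a subbuilding.
\end{prop}
\begin{proof}
The type of $B$ is $A_4$, $B_4$, $D_4$, $F_4$, $A_5$, $B_5$ or $D_5$. The full symmetry groups of the Coxeter complexes $D_4$ and $D_5$ are the Weyl groups of $F_4$ and $B_5$. In these two cases we enlarge $W$ accordingly, and $G$ still acts by automorphisms. So we may omit $D_4$ and $D_5$ from the list, provided we use thickness only in type $A_n$.

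By Proposition~\ref{roots}, $\A$ contains no root point. We show that the vertices in $\A$ have at most two different types. The vertices of a face have distinct types, so Proposition~\ref{faces} then gives a chamber in $C$, and Proposition~\ref{chamber} finishes the proof.

{\em Types $B_4$ and $F_4$.} Two of the four vertex types consist of root points.

{\em Type $B_5$.} The vertex types are represented by the vectors $e_1+\dots+e_k$ with $1\leq k\leq5$. For $k=1,2$ these are root points. Two vertices of type $k=5$ are represented, in a common flat, by vectors with entries $\pm1$. If their distance lies strictly between $\pihalf$ and $\pi$, the vectors agree in one or two places, so their midpoint is a root point. As $\A$ is convex, its vertices of this type form a $G$-invariant set of diameter $\leq\pihalf$. This set is empty by Lemma~\ref{fix}.

{\em Types $A_4$ and $A_5$.} The vertices are the proper nonzero subspaces of a vector space of dimension $5$ or $6$ over a division ring. In the flat given by a basis, a coordinate subspace is represented by its indicator vector modulo constants. Let $U\in\A$ be a subspace and let $\ell\in\A$ be a one-dimensional subspace not contained in $U$. They are not antipodal, so $U+\ell$ is a proper subspace. It lies on the segment between them, and hence in $\A$. It follows that the span of all one-dimensional subspaces in $\A$, if there are any, is a vertex in $\A$. Dually, so is the intersection of all hyperplanes in $\A$, if there are any. These one or two vertices would form a $G$-invariant subset of $\A$, and $G$ would fix its midpoint. So $\A$ contains no one-dimensional subspace and no hyperplane. This settles $A_4$.

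In type $A_5$, two three-dimensional subspaces at distance strictly between $\pihalf$ and $\pi$ meet in dimension one. Their midpoint is represented by $(2,1,1,1,1,0)\equiv(1,0,0,0,0,-1)$, which is a root point. As in type $B_5$, it follows that $\A$ contains no three-dimensional subspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b), (c) and (d)]
In (b) we may assume $\dim C=\dim B=3$, by Theorem~\ref{BLthm}(i). Pass to the thick structure of $B$, which $G$ preserves. If it has an irreducible factor of dimension three, this factor is $B$ and Proposition~\ref{lowrank} applies. Otherwise Lemma~\ref{join} applies, by Theorem~\ref{BLthm}(i). This proves (b).

Part (d) follows from (b) and Lemma~\ref{join}. For (c), pass again to the thick structure. Either it is covered by (d), or it is irreducible and covered by Proposition~\ref{lowrank}.
\end{proof}

\subsection{Convex subsets containing a chamber}

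\begin{proof}[Proof of Theorem~\ref{main}(a)]
Each $C\cap B_i$ contains a chamber of $B_i$, so by Lemma~\ref{join} we may assume that $B$ is irreducible. If $\dim B\leq3$, use (b). Otherwise $B$ has type $A_n$, $B_n$, $D_n$, $E_6$, $E_7$ or $E_8$, and the assertion follows from Propositions~\ref{roots} and~\ref{chamber}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{allcc}]
A convex subcomplex $K$ is the join of the subcomplexes $K\cap B_i$. These satisfy the conjecture, by Theorem~\ref{main}(b) if $B_i$ has type $H_4$ and by \cite[Cor.\ 1.3]{Ramos} otherwise. If there is no fixed point in $K$, then each of them is empty or a subbuilding by Lemma~\ref{join}. Hence $K$ is a subbuilding.
\end{proof}

\begin{rem}
In any dimension, a top-dimensional counterexample to Conjecture~\ref{scc} in an irreducible building contains no chamber. By Proposition~\ref{faces} it contains a two-dimensional face none of whose vertices has an antipode in it.
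\end{rem}

\section{A convex subset of large circumradius}

We now prove Theorem~\ref{example}. Let $B$ be the join of four sets of four points each, a thick building of type $A_1\circ A_1\circ A_1\circ A_1$. Its cone is $E=T_1\times\dots\times T_4$, where each $T_k$ consists of four rays issuing from a point. Call one ray of $T_k$ {\em positive}. Call the other three {\em negative}, and label them by the elements of $\{1,2,3,4\}\setminus\{k\}$.

For $x\in E$ let $x_k\in\R$ be the signed distance of the $k$-th component from the origin of $T_k$, and put $s(x)=x_1+x_2+x_3+x_4$. Each tuple $I=(i_1,\dots,i_4)$ with $i_k\neq k$ determines a flat $F_I$. Its $k$-th factor is the union of the positive ray and the ray labelled $i_k$. The coordinates $x_k$ identify $F_I$ with $\R^4$, and these flats cover $E$.

The set $C$ will be a small perturbation of the ball $\{s\geq0\}$. For a constant $\delta>0$ we attach the following linear forms to $I$:
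\begin{itemize}
\item for each $k$, the form $\ell_k=-\frac52x_k-x_{i_k}$, which is said to {\em depend on} $k$;
\item for each ordering $(j,j',k,m)$ of $\{1,2,3,4\}$ with $i_j=i_{j'}=m$, the form
\[
g_{jk}=-(1+\delta)x_j+(1+2\delta)x_k ,
\]
which is said to {\em depend on} $j$ and on $j'$.
\end{itemize}
Let $h_I:\R^4\to\R$ be the maximum of these forms. If two tuples differ only at $k$, they have the same forms not depending on $k$.

\begin{lem}\label{dominate}
For small $\delta>0$ the following holds for all $I$ and $k$. If $x\neq0$, $s(x)=0$ and $x_k\geq0$, then every form of $I$ depending on $k$ is strictly smaller than $h_I$ at $x$.
\end{lem}
\begin{proof}
We begin with the forms $g_{jk}$. Let $(j,j',k,m)$ be an ordering with $i_j=i_{j'}=m$, and let $x\neq0$ satisfy $s(x)=0$ and $\max(x_j,x_{j'})\geq0$. By compactness it suffices to treat $\delta=0$ and to prove that
\[
x_k-x_j<\max(\ell_1,\ell_2,\ell_3,\ell_4).
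\]
We may assume $x_j\leq x_{j'}$, since otherwise exchanging $j$ and $j'$ increases the left side. Then $x_{j'}\geq0$, and
\[
\ell_j-(x_k-x_j)=x_{j'}-\tfrac12x_j
\]
is positive unless $x_j=x_{j'}=0$. In that case $x_m=-x_k\neq0$. If $x_k>0$, then $\ell_m\geq\frac32x_k>x_k$. If $x_k<0$, then $\ell_k\geq\frac32|x_k|>x_k$.

Now consider $\ell_k$, and suppose that $x_k\geq0$ and $\ell_k=h_I$ at $x$. Let $x_j=-a<0$ be the smallest coordinate and put $m=i_j$. Then
\[
h_I=\ell_k\leq a-\tfrac52x_k\leq a .
\]
If $m=k$, then $\ell_j=\frac52a-x_k>\ell_k$, a contradiction. So $m\neq k$; let $j'$ be the fourth index. We have $\ell_j=\frac32a+x_k+x_{j'}\leq a$, that is, $-x_{j'}\geq\frac12a+x_k$. If $i_{j'}=m$, then $g_{jk}$ is a form of $I$ and $g_{jk}\geq(1+\delta)a>a$. Otherwise $i_{j'}\in\{j,k\}$, so $x_{i_{j'}}\leq x_k$ and
\[
\ell_{j'}\geq\tfrac52\bigl(\tfrac12a+x_k\bigr)-x_k\geq\tfrac54a>a .
\]
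Both cases contradict $h_I\leq a$.
\end{proof}

Fix such a $\delta$. By compactness there is $\theta>0$ such that Lemma~\ref{dominate} remains true with $|s(x)|\leq\theta|x|$ in place of $s(x)=0$. Choose $\eps>0$ so small that $\eps|h_I(x)|\leq\theta|x|$ for all $I$ and $x$, and that $s-\eps\ell$ has positive coefficients for each of our forms $\ell$. Put
\[
X_I=\{x\in F_I:\ s(x)\geq\eps h_I(x)\},\qquad X=\bigcup_IX_I,\qquad C=X\cap B .
\]
Each $X_I$ is a closed convex polyhedral cone in $F_I$, and it is stable under increasing a coordinate.

\begin{lem}
We have $X\cap F_I=X_I$ for all $I$, and $X$ is convex.
\end{lem}
\begin{proof}
Let $x\in X_I\cap F_J$. We show that $x\in X_J$. We have $x_k\geq0$ wherever $I$ and $J$ differ. Changing one entry at a time, we may assume that they differ only at $k$. If $x\notin X_J$, then
\[
\eps h_I(x)\leq s(x)<\eps h_J(x).
\]
In particular $x\neq0$ and $|s(x)|\leq\theta|x|$. So $h_J(x)$ is attained by a form which does not depend on $k$. This is also a form of $I$, whence $h_J(x)\leq h_I(x)$, a contradiction.

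For $x,y\in X$, call $k$ a {\em conflict} if the $k$-th components of $x$ and $y$ lie in the interiors of different negative rays. We show that $xy\subseteq X$ by induction on the number of conflicts. If there is none, then $x$ and $y$ lie in a common $F_I$ and hence in $X_I$.

Let $k$ be a conflict, and let $u$ be the point of $xy$ with $u_k=0$. Replace the $k$-th components of $x$ and $y$ by the origin of $T_k$. This increases a coordinate, so the resulting points lie in $X$. They have fewer conflicts, and $u$ lies on the segment between them. Thus $u\in X$. The pairs $x,u$ and $u,y$ also have fewer conflicts than $x,y$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
The set $C$ is closed and convex, and it contains the chamber $\{x_1,\dots,x_4\geq0\}$. The antipodes of the center of this chamber have four negative coordinates, so they do not lie in $C$. Hence $C$ is not a subbuilding.

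For $m=1,\dots,4$ choose $I$ with $i_j=m$ for all $j\neq m$. Let $y^m\in F_I$ have $m$-th coordinate $3$ and all other coordinates $-1$. At $y^m$ the forms of $I$ take the values
\[
\ell_j=-\tfrac12\quad(j\neq m),\qquad\ell_m=-\tfrac{13}{2},\qquad g_{jk}=-\delta .
\]
For the last value, note that any ordering which defines a form $g_{jk}$ of $I$ ends in $m$. So $h_I(y^m)<0=s(y^m)$. For small $t>0$, all four points $u^m=y^m-t(1,1,1,1)$, each formed in its own flat, therefore belong to $X$.

Suppose that $C$ lies in the closed ball of radius $\pihalf$ about $z\in B$, so that $\ip{z}{\cdot}\geq0$ on $X$. As $X$ contains the positive ray of each factor, all $z_k$ are nonnegative. Thus $z$ lies in every $F_I$. The coordinate vectors of $y^1,\dots,y^4$ add up to zero, and so
\[
\sum_{m=1}^4\ip{z}{u^m}=-4t\,s(z)<0 ,
\]
a contradiction.
\end{proof}

\begin{rem}
Joining $B$ and $C$ with a sphere gives examples in every dimension $\geq3$. We do not decide Question~\ref{gap} in dimension two. The set $C$ does have a center, by Theorem~\ref{main}(a), so it is not a counterexample to Conjecture~\ref{scc}.
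\end{rem}

\end{document}
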